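\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title[ ]{Quasi-periodic operators with nonperturbative absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $v:\T^d\to\R$ be Lipschitz and let
$(H_{\lambda v,\alpha,\theta}u)(x)=u(x+1)+u(x-1)+\lambda v(\theta+x\alpha)u(x)$ on $\ell^2(\Z)$.
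Bourgain and Jitomirskaya proved that if $d=1$ and $v$ is real analytic, then the spectrum is purely absolutely continuous for almost every $(\alpha,\theta)$ once $|\lambda|$ is below a threshold depending on $v$ alone. We prove the converse: such a threshold exists only if $v(\theta)=w(k\cdot\theta)$ with $k\in\Z^d$ and $w$ real analytic. For every other $v$, and every $\lambda$ outside a set of zero capacity, there is a positive measure set of Diophantine frequencies at which the operator has exponentially decaying eigenfunctions for almost every phase.
\end{abstract}

\maketitle

\section{Introduction}

A quasi-periodic Schr\"odinger operator on $\ell^2(\Z)$ has the form
\begin{equation*}
(H_{\lambda v,\alpha,\theta}u)(x)=u(x+1)+u(x-1)+\lambda v(\theta+x\alpha)u(x).
\end{equation*}
The potential $v$ is a real function on $\T^d=\R^d/\Z^d$, the coupling $\lambda$ is real, and the frequency $\alpha$ and the phase $\theta$ lie in $\T^d$. See \cite{DF} for background. When $1,\alpha_1,\dots,\alpha_d$ are rationally independent, the spectrum $\Sigma_\alpha$ does not depend on $\theta$. We write $L(\alpha,E)$ for the Lyapunov exponent.

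At small coupling one expects absolutely continuous spectrum. For analytic $v$ and Diophantine\footnote{That is, $\|k\cdot\alpha\|\ge\kappa|k|^{-\tau}$ for some $\kappa,\tau>0$ and all $k\in\Z^d\setminus\{0\}$, where $\|\cdot\|$ is the distance to $\Z$.} $\alpha$ this goes back to Eliasson \cite{El}, and it remains true for sufficiently differentiable $v$ \cite{Cai}. These results are \emph{perturbative}: the bound on $\lambda$ depends on $\alpha$. Bourgain and Jitomirskaya \cite{BJ} removed this dependence for $d=1$ and analytic $v$. They found $\lambda_0(v)>0$ such that the spectrum is purely absolutely continuous for $|\lambda|<\lambda_0(v)$, all Diophantine $\alpha$ and almost every $\theta$. For small $\lambda$, again independently of $\alpha$, Puig \cite{Pu} proved that the Schr\"odinger cocycle is reducible at almost every energy. Avila and Jitomirskaya \cite{AJ} proved almost reducibility and extended absolute continuity to all phases. Such results are called \emph{nonperturbative}.

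\medskip
{\bf Question:} Which potentials $v$ have a threshold $\lambda_0(v)>0$ below which the spectrum is purely absolutely continuous for almost every frequency and phase?
\medskip

We answer this for all Lipschitz potentials and all $d$. Call $v$ a \emph{one-frequency} potential if $v(\theta)=w(k\cdot\theta)$ for some primitive $k\in\Z^d$ and some $w:\T\to\R$. For $d=1$ every $v$ is of this form. A set is \emph{polar} if it lies in a Borel set of zero logarithmic capacity. Polar sets have Hausdorff dimension zero.

\begin{theorem}\label{Main}
Let $v:\T^d\to\R$ be Lipschitz. Suppose that either
\begin{itemize}
\item[(a)] $v(\theta)=w(k\cdot\theta)$ is a one-frequency potential, $w$ is not real analytic, and $\lambda$ lies outside a certain polar set depending only on $w$; or
\item[(b)] $v$ is not a one-frequency potential and $\lambda\neq0$.
\end{itemize}
Then every neighborhood of $0\in\T^d$ contains a positive measure set of Diophantine $\alpha$ with the following properties.
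\begin{itemize}
\item[(i)] The set $\{E\in\Sigma_\alpha:L(\alpha,E)>0\}$ has positive Lebesgue measure.
\item[(ii)] For almost every $\theta$, the operator has an exponentially decaying eigenfunction whose eigenvalue lies in this set.
\end{itemize}
\end{theorem}

\begin{corollary}\label{Cor}
For a Lipschitz function $v:\T^d\to\R$ the following are equivalent.
\begin{enumerate}
\item $v(\theta)=w(k\cdot\theta)$ with $k\in\Z^d$ primitive and $w$ real analytic.
\item For all sufficiently small $|\lambda|$, the spectrum of $H_{\lambda v,\alpha,\theta}$ is purely absolutely continuous for almost every $(\alpha,\theta)$.
\item For a non-polar set of $\lambda$, the operator $H_{\lambda v,\alpha,\theta}$ has no eigenvalues for almost every $(\alpha,\theta)$.
\item For a non-polar set of $\lambda$, and almost every $\alpha$, $L(\alpha,\cdot)$ vanishes almost everywhere on $\Sigma_\alpha$.
\end{enumerate}
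\end{corollary}

\begin{remark}
At the energies in (i) the cocycle has positive exponent without being uniformly hyperbolic, so it is neither reducible nor almost reducible. We do not claim that the spectrum is pure point. We do not know whether the polar set in (a) can always be taken to be $\{0\}$.
\end{remark}

We now compare Theorem \ref{Main} with earlier work. Bourgain \cite{Bo} showed that the nonperturbative theorem fails for $d=2$. If $v$ is a trigonometric polynomial with a nondegenerate maximum, then an arbitrarily small coupling produces point spectrum for a positive measure set of small frequencies. Part (b) needs neither analyticity nor nondegeneracy.

For $d=1$, Avila and Krikorian found Gevrey counterexamples to nonperturbative reducibility. That work is unpublished, and we know it through the reports in \cite{AF,CGYZ}. Fayad and Krikorian \cite{FK} asked what happens in quasi-analytic classes. In the positive direction, Cheng, Ge, You and Zhou \cite{CGYZ} proved rotations reducibility in ultra-differentiable classes under a smallness condition that is independent of $\alpha$ but depends on the rotation number. These results concern classes of potentials, and an example in a class says nothing about its other members. Part (a) is a rigidity statement: the nonperturbative conclusion for one given potential forces that potential to be analytic.

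The proof passes through rational frequencies. Roughly speaking, a potential has a \emph{crossing} at a rational frequency if some band of the periodic operator moves completely across a fixed energy as the phase varies.

The main step is to deduce analyticity from the absence of crossings. At frequency $1/q$ the lowest bands are exponentially narrow. If there is no crossing, they are therefore independent of the phase up to an exponentially small error. This information is nonlinear in the potential, and it concerns only some of the bands. We encode it in a difference of heat traces, which is an entire function of time and coupling. Three applications of the maximum principle carry the exponential smallness from a non-polar set of couplings to a neighborhood of coupling zero. There the trace can be linearized, and it gives $|\hat w(q)|\le e^{-cq}$. This may be read as a converse to the generalized Chambers formula of Jitomirskaya and Marx \cite{JM}, which derives exponentially small phase dependence from analyticity.

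The other step shows that a crossing produces localized states at nearby frequencies. Point spectrum near rational frequencies was obtained for analytic potentials in \cite{Bo} and, for peaked ones, by Bjerkl\"ov and Krikorian \cite{BK}. For $C^1$ potentials at large coupling see Bjerkl\"ov \cite{Bj}. We use a multiscale scheme in the tradition of \cite{FS}, and the $L^1$ continuity of the Lyapunov exponent as in \cite{AD}. Double resonances are removed by varying the frequency, following Bourgain and Goldstein \cite{BG}, with a maximal inequality in place of semi-algebraic sets. Related ways of locating spectrum through the ranges of finite volume eigenvalues appear in \cite{Bo,GSV}.

\section{Notation and preliminary facts}

In this section $V=\lambda v$ is continuous and $H=H_{V,\alpha,\theta}$. We use the sup-norm on $\R^d$ and $\T^d$, and $|S|$ is the Lebesgue measure of $S$. When $V$ is Lipschitz, $K\ge1$ is a Lipschitz constant for it. The standard facts quoted below can be found in \cite{DF,Te}.

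For a finite interval $I=[x_1,x_2]\subset\Z$, let $H_I$ be the restriction of $H$ to $I$. Put $P_I=\det(H_I-E)$ and $G_I=(H_I-E)^{-1}$. If $H\psi=E\psi$ on $I$ and $x\in I$, then
\begin{equation}\label{Poisson}
\psi(x)=-G_I(x,x_1)\psi(x_1-1)-G_I(x,x_2)\psi(x_2+1).
\end{equation}
Suppose $G_{I'}$ exists for all subintervals $I'\subset I$. Let $T=[t_1,t_2]$ with $x_1\le x<t_1\le t_2<x'\le x_2$. Two uses of the resolvent identity, together with $|G_T(t_1,t_2)|=|P_T|^{-1}$, give
\begin{equation}\label{Factor}
|G_I(x,x')|=|G_{[x_1,t_2]}(x,t_1-1)|\;|P_T|^{-1}\,|G_I(t_2+1,x')|.
\end{equation}

Let $A_\ell(\theta)$ be the transfer matrix across $[1,\ell]$. Up to sign, its entries are the determinants $P_T$ with
\begin{equation}\label{Four}
T\in\{[1,\ell],\,[2,\ell],\,[1,\ell-1],\,[2,\ell-1]\}.
\end{equation}
The Lyapunov exponent $L(\alpha,E)=\inf_\ell\ell^{-1}\int\ln\|A_\ell(\theta)\|\,d\theta$ is upper semicontinuous. Let $dN_\alpha$ be the average over $\theta$ of the spectral measure of $\delta_0$. The Thouless formula reads
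\begin{equation}\label{Thouless}
L(\alpha,E)=\int\ln|E-E'|\,dN_\alpha(E').
\end{equation}
For rational $\alpha$ it follows by averaging the formula for periodic operators over $\theta$.

Let $\alpha_0\in\Q^d$ and $q\alpha_0\in\Z^d$. Then $H_{V,\alpha_0,\theta}$ is $q$-periodic, and its spectrum consists of $q$ bands. The $j$-th band contains the $j$-th eigenvalue of the $q\times q$ matrix with periodic boundary conditions. The integrated density of states $N(\theta,E)$ of this operator is jointly continuous. For $E$ outside the spectrum, $qN(\theta,E)$ is the number of periodic eigenvalues below $E$.

\begin{definition}
$V$ has a \emph{crossing} at $\alpha_0\in\Q^d$ if there are $E\in\R$ and $\theta_\pm\in\T^d$ such that
\begin{equation*}
E\notin\sigma(H_{V,\alpha_0,\theta_-})\cup\sigma(H_{V,\alpha_0,\theta_+})
\quad\text{and}\quad N(\theta_-,E)\ne N(\theta_+,E).
\end{equation*}
\end{definition}

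Having a crossing at $\alpha_0$ is an open condition on $V$ in the sup-norm, and it is unaffected by adding a constant to $V$. Multiplication by $(-1)^x$ conjugates $H_{V,\alpha,\theta}$ to $-H_{-V,\alpha,\theta}$. Hence $V$ has a crossing if and only if $-V$ does.

\begin{theorem}\label{Loc}
Let $V:\T^d\to\R$ be Lipschitz, with a crossing at $\alpha_0$. Then every neighborhood of $\alpha_0$ contains a positive measure set of Diophantine $\alpha$ for which {\rm(i)} and {\rm(ii)} of Theorem \ref{Main} hold.
\end{theorem}

Theorem \ref{Loc} is proved in Section \ref{SecLoc}. The next three lemmas are proved in the Appendix.

\begin{lemma}\label{Weyl}
Let $\alpha_0$, $q$ and $N$ be as above, and let $\alpha=\alpha_0+\xi/(Mq)$ with $\xi\in\R^d$. As $M\to\infty$, the number of eigenvalues of $H_{[1,Mq]}$ in $(-\infty,E]$, divided by $Mq$, converges to
\begin{equation*}
\Phi(\theta,\xi,E)=\int_0^1N(\theta+t\xi,E)\,dt,
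\end{equation*}
uniformly for $(\theta,\xi,E)$ in compact sets.
\end{lemma}

\begin{lemma}\label{Thin}
For every $\delta>0$ there are $c>0$ and $q_0$ with the following property. If $W:\T\to\R$ satisfies $W\ge b+2+\delta$ on an arc of length $\delta$, then for all $q\ge q_0$ and all $\theta$,
\begin{equation*}
|\sigma(H_{W,1/q,\theta})\cap(-\infty,b]|\le e^{-cq}.
\end{equation*}
\end{lemma}

\begin{lemma}\label{Green}
Let $V$ be Lipschitz, $J\subset\R$ a compact interval and $\gamma>0$. There are $c_0,C>0$ and, for all large $n$, Borel sets $\mathcal B_n\subset\T^d\times J$ with the following properties. For each $\alpha$,
\begin{equation*}
|\{E:(\alpha,E)\in\mathcal B_n\}|\le Cn^{-1/(50d)}.
\end{equation*}
Suppose that $E\in J$, $(\alpha,E)\notin\mathcal B_n$, $L(\alpha,E)\ge\gamma$, and
\begin{equation}\label{DC}
\|k\cdot\alpha\|\ge n^{-1/2}|k|^{-d-1}\quad\text{for all }k\in\Z^d\setminus\{0\}.
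\end{equation}
If $\theta$ and $I$ are such that $\|G_{I'}\|\le2n^{360}$ for all subintervals $I'\subset I$, then
\begin{equation*}
|G_I(x,x')|\le e^{-c_0n}\quad\text{for }x,x'\in I,\ |x-x'|\ge n.
\end{equation*}
\end{lemma}

\section{Proof of Theorem \ref{Main}}

The key result is the existence of crossings. It requires only continuity of the potential.

\begin{theorem}\label{Cross}
Let $v:\T^d\to\R$ be continuous. In each of the cases {\rm(a)} and {\rm(b)} of Theorem \ref{Main}, there is $p\in\Z^d$ such that $\lambda v$ has a crossing at $p/q$ for infinitely many $q$.
\end{theorem}

We use two facts about a bounded plane domain $\Omega$. Kellogg's theorem says that the irregular boundary points of $\Omega$ form a polar set \cite[\S4.2]{Ra}. The two-constants theorem \cite[\S4.3]{Ra} concerns a function $u$ that is subharmonic near $\overline\Omega$. If $u\le A$ on a Borel set $S\subset\partial\Omega$ and $u\le0$ on $\partial\Omega\setminus S$, where $A\ge0$, then $u$ is at most $A$ times the harmonic measure of $S$.

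\begin{lemma}\label{Propagate}
Let $\mathcal L\subset(0,\infty)$ be compact and not polar, and let $a>0$. There are $\tau\in(0,1)$ and $R_0$ with the following property. Let $R\ge R_0$, and let $F$ be an entire function on $\C^2$ such that
\begin{align}
|F(t,z)|&\le e^{|\re z|}&&\text{for }\re t\ge0,\ z\in\C,\label{F1}\\
|F(t,\pm\lambda t)|&\le e^{-a\re t}&&\text{for }\re t\ge0,\ |t|\le R,\ \lambda\in\mathcal L.\label{F2}
\end{align}
Then $|\partial_zF(\tau R,0)|\le e^{-a\tau R/4}$.
\end{lemma}

\begin{proof}
\emph{Step 1: complex couplings.} Let $D=\{|\lambda|<\rho\}$ be a disc containing $\mathcal L$. Then $\Omega=D\setminus\mathcal L$ is a domain with $\partial\Omega=\partial D\cup\mathcal L$. By Kellogg's theorem, some $\lambda_*\in\mathcal L$ is a regular boundary point. The harmonic measure $\omega(\lambda)$ of $\partial D$ in $\Omega$ therefore tends to $0$ as $\lambda\to\lambda_*$. Choose $r>0$ so that $\{|\lambda-\lambda_*|\le r\}\subset D$ and $(\rho+a)\omega\le a/4$ at all points of $\Omega$ in this disc.

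Fix $t$ with $\re t\ge0$ and $|t|\le R$. The subharmonic function
$\lambda\mapsto\ln|F(t,\pm\lambda t)|+a\re t$
is at most $0$ on $\mathcal L$ by \eqref{F2}, and at most $(\rho+a)|t|$ on $\partial D$ by \eqref{F1}. Thus
\begin{equation}\label{F3}
\ln|F(t,\pm\lambda t)|+a\re t\le aR/4\quad\text{for }\lambda\in\C,\ |\lambda-\lambda_*|\le r.
\end{equation}

\emph{Step 2: parallel lines.} Let $y\in\R$ with $|y|\le rR$. On the half-disc $\{\re t\ge0,\ |t|\le R\}$ consider
\begin{equation*}
u(t)=\ln|F(t,\pm\lambda_*t+iy)|+a\re t.
\end{equation*}
On the diameter, $u\le0$ by \eqref{F1}. On the semicircle, $\pm\lambda_*t+iy=\pm\lambda t$ with $|\lambda-\lambda_*|=|y|/R\le r$, so $u\le aR/4$ by \eqref{F3}. The harmonic measure of the semicircle at a real point $t$ is $\frac4\pi\arctan(t/R)\le2t/R$. Hence $u(t)\le at/2$, that is,
\begin{equation}\label{F4}
|F(t,\pm\lambda_*t+iy)|\le e^{-at/2}\quad\text{for }0<t<R,\ |y|\le rR.
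\end{equation}

\emph{Step 3: between the two lines.} Choose $\tau\in(0,1)$ so small that
$ar^2/(4\lambda_*^2\tau^2)\ge\lambda_*+a/2$, and put $t=\tau R$. Consider
\begin{equation*}
h(z)=F(t,z)\exp\Big(\frac{az^2}{4\lambda_*^2t}\Big)\quad\text{on}\quad
\{|\re z|\le\lambda_*t,\ |\im z|\le rR\}.
\end{equation*}
On the vertical sides, $|h|\le e^{-at/4}$ by \eqref{F4}. On the horizontal sides, \eqref{F1} gives
\begin{equation*}
\ln|h|\le t\Big(\lambda_*+\frac a4-\frac{ar^2}{4\lambda_*^2\tau^2}\Big)\le-\frac{at}4.
\end{equation*}
So $|h|\le e^{-at/4}$ on the whole rectangle, which contains the unit disc when $R$ is large. Since $h'(0)=\partial_zF(t,0)$, Cauchy's estimate completes the proof.
\end{proof}

\begin{lemma}\label{Analytic}
Let $w:\T\to\R$ be continuous and let $\mathcal L\subset(0,\infty)$ be compact and not polar. Suppose there is $q_1$ such that $\lambda w$ has no crossing at $1/q$ whenever $\lambda\in\mathcal L$ and $q\ge q_1$. Then $w$ is real analytic.
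\end{lemma}

\begin{proof}
We may assume that $w$ is not constant. After adding a constant to $w$ and rescaling $w$ and $\mathcal L$, we have $\min w=-1$ and $\max w=1$. Put $a=\frac13\min\mathcal L$ and $a'=\max\mathcal L$. Below, $q$ is large, and all constants depend only on $w$, $\mathcal L$ and $q_1$.

On $\ell^2(\Z/q\Z)$ define
\begin{equation*}
(Tu)(x)=u(x+1)+u(x-1)+2u(x),\qquad (B_\theta u)(x)=w(\theta+x/q)u(x).
\end{equation*}
Then $T\ge0$ and $\|B_\theta\|\le1$. Let $\mu=\pm\lambda$ with $\lambda\in\mathcal L$, and let $e_1(\theta)\le\dots\le e_q(\theta)$ be the eigenvalues of $T+\mu B_\theta$. They are the periodic eigenvalues of $H_{\mu w,1/q,\theta}+2$, and they are at least $-a'$.

On an arc where $\pm w\ge5/6$ we have $\mu w\ge5a/2$. Lemma \ref{Thin} with $b=2a-2$ gives $c_1>0$ such that
\begin{equation}\label{Narrow}
|\sigma(H_{\mu w,1/q,\theta}+2)\cap(-\infty,2a]|\le e^{-c_1q}\quad\text{for all }\theta.
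\end{equation}
We claim that for all $\theta,\theta'$ and $j$,
\begin{equation}\label{Rigid}
\min\{e_j(\theta),e_j(\theta')\}\le a\quad\Longrightarrow\quad|e_j(\theta)-e_j(\theta')|\le2e^{-c_1q}.
\end{equation}
If not, we may assume $e_j(\theta)\le a$ and $e_j(\theta')>e_j(\theta)+2e^{-c_1q}$. The open interval from $e_j(\theta)$ to $\min\{e_j(\theta'),2a\}$ is then longer than $2e^{-c_1q}$. By \eqref{Narrow} it contains a point outside the spectra for both $\theta$ and $\theta'$. At least $j$ periodic eigenvalues lie below this point for $\theta$, and at most $j-1$ for $\theta'$. So $\mu w$ has a crossing at $1/q$, and then so does $\lambda w$. This contradiction proves \eqref{Rigid}.

Fix $\theta,\theta'$ and define
\begin{equation*}
F(t,z)=\frac1{3q}\tr\big(e^{-tT-zB_\theta}-e^{-tT-zB_{\theta'}}\big).
\end{equation*}
If $\re t\ge0$, the Hermitian part of each exponent is at most $|\re z|$. Each exponential thus has norm at most $e^{|\re z|}$, and \eqref{F1} holds.

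Next, $3qF(t,\mu t)=\sum_j(e^{-te_j(\theta)}-e^{-te_j(\theta')})$. Let $\re t\ge0$. A term in which both eigenvalues exceed $a$ has modulus at most $2e^{-a\re t}$. By \eqref{Rigid}, any other term has modulus at most $2|t|e^{a'|t|-c_1q}$. This is at most $e^{-a\re t}$ when
\begin{equation*}
|t|\le R:=c_2q,\qquad c_2=\min\Big\{1,\frac{c_1}{2(a+a')}\Big\}.
\end{equation*}
So \eqref{F2} holds, and Lemma \ref{Propagate} gives $|\partial_zF(t,0)|\le e^{-c_3q}$ at $t=\tau R$, with $c_3=a\tau c_2/4$.

The operator $T$ commutes with translations, so all diagonal entries of $e^{-tT}$ are equal. Therefore
\begin{equation*}
3q\,\partial_zF(t,0)=-\tr(e^{-tT})\,\big(S(\theta)-S(\theta')\big),\qquad
S(\theta)=\frac1q\sum_{x=1}^qw(\theta+x/q).
\end{equation*}
The lowest eigenvalue of $T$ is at most $\pi^2/q^2$ and $t\le q$, so $\tr e^{-tT}\ge1/2$. It follows that the oscillation of $S$ is at most $6qe^{-c_3q}$. Since $\hat w(q)=\hat S(q)$, we obtain
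\begin{equation*}
|\hat w(-q)|=|\hat w(q)|\le6qe^{-c_3q}
\end{equation*}
for all large $q$. Hence $w$ is real analytic.
\end{proof}

\begin{lemma}\label{Multi}
Let $V:\T^d\to\R$ be continuous and not a one-frequency potential. There is $p\in\Z^d$ such that $V$ has a crossing at $p/q$ for all large $q$.
\end{lemma}

\begin{proof}
There are linearly independent $k_1,k_2\in\Z^d$ with $\hat V(k_1)\hat V(k_2)\neq0$. Choose $p\in\Z^d$ with $k_1\cdot p=0$ and $k_2\cdot p\ne0$. Let $V_\theta(t)=V(\theta+tp)$ for $t\in\T$, and let $\nu_\theta$ be the distribution of $V_\theta$. Since $\hat V(k_1)\ne0$, the mean of $\nu_\theta$ is not constant in $\theta$. Since $\hat V(k_2)\neq0$, the open set $U=\{\theta:V_\theta\text{ is not constant}\}$ is not empty.

Suppose $\nu_\theta$ were locally constant on $U$. On a component of $U$, the oscillation of $V_\theta$ would be a positive constant. By continuity that component would be closed, hence equal to $\T^d$, and the mean of $\nu_\theta$ would be constant. So there are $\theta\in U$ and points $\theta'$ arbitrarily close to it with $\nu_{\theta'}\neq\nu_\theta$. Fix $\theta'$ so close that the ranges of $V_\theta$ and $V_{\theta'}$ have a common interior point $b$. The probability measures $\nu_\theta,\nu_{\theta'}$ differ on $(-\infty,b)$ or on $(b,\infty)$. Replacing $V$ by $-V$ if necessary, we assume the former.

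Let $N^{\rm fr}$ be the integrated density of states for the zero potential, so that $\supp dN^{\rm fr}=[-2,2]$. For a $q$-periodic operator, the normalized eigenvalue counting function on one period is within $O(1/q)$ of the integrated density of states. Apply Lemma \ref{Weyl} at the rational frequency $0$, with period $1$ and $\xi=p$. It shows that the integrated density of states of $H_{V,p/q,\theta}$ tends locally uniformly to $N^{\rm fr}*\nu_\theta$ as $q\to\infty$, and likewise for $\theta'$.

By the Titchmarsh convolution theorem \cite[Theorem 4.3.3]{Ho}, convex hulls of compact supports add under convolution. Hence
\begin{equation*}
\min\supp\big(dN^{\rm fr}*(\nu_\theta-\nu_{\theta'})\big)=-2+\min\supp(\nu_\theta-\nu_{\theta'})<b-2.
\end{equation*}
So the continuous function $N^{\rm fr}*(\nu_\theta-\nu_{\theta'})$ has no zero on some nondegenerate compact interval $J\subset(-\infty,b-2)$. For large $q$, the two integrated densities of states differ everywhere on $J$. Both $V_\theta$ and $V_{\theta'}$ exceed $b$ somewhere, so by Lemma \ref{Thin} the two spectra do not cover $J$. Any remaining point of $J$ gives a crossing.
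\end{proof}

\noindent{\bf Proof of Theorem \ref{Cross}}
\begin{proof}
Case (b) is Lemma \ref{Multi}. In case (a), let
\begin{equation*}
\mathcal L_m=\{\lambda\in[1/m,m]:\lambda w\text{ has no crossing at }1/q\text{ for any }q\ge m\}.
\end{equation*}
This set is compact, and it is polar by Lemma \ref{Analytic}. For $\lambda$ outside the polar set $\{0\}\cup\bigcup_m(\mathcal L_m\cup-\mathcal L_m)$, the potential $\lambda w$ has a crossing at $1/q$ for infinitely many $q$. Choose $p\in\Z^d$ with $k\cdot p=1$. Then $H_{\lambda v,p/q,\theta}=H_{\lambda w,1/q,k\cdot\theta}$, so $\lambda v$ has a crossing at $p/q$ for the same $q$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{Main} and Corollary \ref{Cor}}
\begin{proof}
Since $p/q\to0$, Theorem \ref{Main} follows from Theorems \ref{Cross} and \ref{Loc}. It shows that each of (3) and (4) implies (1). Clearly (2) implies (3).

Assume (1). Then $H_{\lambda v,\alpha,\theta}=H_{\lambda w,k\cdot\alpha,k\cdot\theta}$, and $k\cdot\alpha$ is Diophantine for almost every $\alpha$. So (2) is the theorem of \cite{BJ} quoted in the Introduction. By \cite[Theorem 1]{Pu}, for small $\lambda$ and every Diophantine frequency the cocycle is reducible at almost every energy. A reducible cocycle with positive exponent is uniformly hyperbolic, so its energy is not in the spectrum. This gives (4).
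\end{proof}

\section{Proof of Theorem \ref{Loc}}\label{SecLoc}

Fix $q$ with $q\alpha_0\in\Z^d$. We single out one coordinate and write $\theta=(s,y)$ and $\alpha=(\beta,\alpha')$, with $s,\beta\in\T$. For $d=1$ the variables $y$ and $\alpha'$ are absent. We will show that, for most $(y,\alpha,E)$ in a suitable box, $E$ is an eigenvalue for some $s$. The first lemma provides the initial scale.

\begin{lemma}\label{Initial}
After a permutation of the coordinates, there are nondegenerate compact cubes $Y\subset\T^{d-1}$ and $X\subset\R^d$, a nondegenerate compact interval $J$, and $c,\gamma>0$ with the following properties. Let $\mathcal A_M=\alpha_0+X/(Mq)$.
\begin{enumerate}
\item For all large $M$ and all $(y,\alpha,E)\in Y\times\mathcal A_M\times J$, there are $s\in\T$ and a unit vector $\psi$ supported in $[1,Mq]$ with
$\|(H_{V,\alpha,(s,y)}-E)\psi\|\le e^{-cM}$.
\item $\sup_{\alpha\in\mathcal A_M}|\{E\in J:L(\alpha,E)<\gamma\}|\to0$ as $M\to\infty$.
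\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_0$ and $\theta_\pm$ give a crossing. Lift $\theta_\pm$ to $\R^d$ and put $\xi_0=\theta_+-\theta_-$. Consider the restriction of $H_{V,\alpha_0,\theta_-}$ to $[1,\infty)$ and the restriction of $H_{V,\alpha_0,\theta_+}$ to $(-\infty,0]$. Near $E_0$ they have only isolated eigenvalues. After moving $E_0$ slightly, we may assume that it is at distance at least $4\rho>0$ from the spectra of these two half-line operators and of the two whole-line operators.

The function $N$ is constant near each of the points $(\theta_\pm,E_0)$. So for small $h>0$,
\begin{equation*}
\Phi(\theta_-+h\xi_0,\xi_0,E_0)-\Phi(\theta_-,\xi_0,E_0)=h\big(N(\theta_+,E_0)-N(\theta_-,E_0)\big)\neq0.
\end{equation*}
Pass from $\theta_-$ to $\theta_-+h\xi_0$ one coordinate at a time. After a permutation of the coordinates, this gives points $(s',y_0)$ and $(s'',y_0)$, as close to $\theta_-$ as we wish, at which $\Phi(\cdot,\xi_0,E_0)$ takes different values. Choose $Y\ni y_0$, $X\ni\xi_0$ and $J\ni E_0$ so small that
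\begin{equation*}
\Phi((s',y),\xi,E)\neq\Phi((s'',y),\xi,E)\quad\text{on }Y\times X\times J.
\end{equation*}
We also arrange that $|E-E_0|$, $K|\theta-\theta_-|$ and $K|\theta+\xi-\theta_+|$ are at most $\rho$ for all $E\in J$, $\xi\in X$ and $\theta\in[s',s'']\times Y$.

Let $M$ be large and $\alpha=\alpha_0+\xi/(Mq)$. By Lemma \ref{Weyl}, the number of eigenvalues of $H_{[1,Mq]}$ in $(-\infty,E]$ is different at $(s',y)$ and at $(s'',y)$. Hence $E$ is an eigenvalue at some intermediate $\theta=(s,y)$. Let $\psi$ be a normalized eigenvector, extended by zero.

Let $m=\lfloor c'M\rfloor$ with $c'>0$ small. On $[1,m]$ the potential of $H_{V,\alpha,\theta}$ is within $2\rho$ of that of $H_{V,\alpha_0,\theta_-}$. Let $\tilde H$ be the operator on $[1,\infty)$ with the first potential on $[1,m]$ and the second beyond. Then $\dist(E,\sigma(\tilde H))\ge\rho$. By the Combes--Thomas estimate, the kernel of $(\tilde H-E)^{-1}$ decays exponentially, with constants depending only on $\rho$. Since
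\begin{equation*}
(\tilde H-E)(\psi1_{[1,m]})=-\psi(m+1)\delta_m+\psi(m)\delta_{m+1},
\end{equation*}
$\psi(1)$ is exponentially small in $M$. The phase at the site $Mq$ is $\theta+\xi$ modulo $\Z^d$, so the same argument with $\theta_+$ applies to $\psi(Mq)$. Finally, $\|(H-E)\psi\|^2=|\psi(1)|^2+|\psi(Mq)|^2$. This proves (1).

The exponent $L(\alpha_0,E)$ is the average over $\theta$ of the exponents of the periodic operators. These are nonnegative, jointly continuous in $(\theta,E)$, and positive on $\{\theta_-\}\times J$. So $L(\alpha_0,\cdot)\ge2\gamma$ on $J$ for some $\gamma>0$. The moments of $dN_\alpha$ are continuous in $\alpha$, so $dN_\alpha\to dN_{\alpha_0}$ weakly as $\alpha\to\alpha_0$. Since the logarithm is locally integrable, \eqref{Thouless} gives $L(\alpha,\cdot)\to L(\alpha_0,\cdot)$ in $L^1(J)$. This proves (2).
\end{proof}

Let $\Lambda_n=[-n,n]\cap\Z$. Let $\mathcal D_n$ be the set of $(y,\alpha,E)$ for which there are $s\in\T$, an integer $x$ with $n^9\le|x|\le n^{90}$, and an interval $I\subset x+\Lambda_n$ such that, at the phase $(s,y)$,
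\begin{equation*}
E\in\sigma(H_{\Lambda_n})\quad\text{and}\quad\dist(E,\sigma(H_I))\le n^{-360}.
\end{equation*}
This set of double resonances is compact.

\begin{lemma}\label{Double}
For all large $n$, all $(y,\alpha')$ and every arc $A\subset\T$,
\begin{equation*}
|\{(\beta,E):\beta\in A,\ (y,(\beta,\alpha'),E)\in\mathcal D_n\}|\le C(|A|n^{-2}+n^{-5}).
\end{equation*}
The constant $C$ and the lower bound on $n$ depend only on $K$.
\end{lemma}

\begin{proof}
Eigenvalues are always numbered in increasing order. Let $f(s,\beta)$ be one of the eigenvalues of $H_{\Lambda_n}$. Call $(\beta,E)$ \emph{regular} for $f$ if
\begin{equation}\label{Regular}
|\{s\in\T:|f(s,\beta)-E|\le t\}|\le n^3t\quad\text{for all }t>0.
\end{equation}
Apply the Hardy--Littlewood maximal inequality to the distribution of $f(\cdot,\beta)$. For each $\beta$, the irregular $E$ form a set of measure at most $Cn^{-3}$. Summing over $f$ accounts for the term $C|A|n^{-2}$.

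Now fix $f$, $x$ and $I$. An eigenvalue of $H_I$ has the form $g(s+x\beta,\beta)$, where $g(u,\beta)$ is an eigenvalue of $H_{I-x}$ at the phase $(u,y+x\alpha')$. Since $I-x\subset\Lambda_n$, both $f$ and $g$ are $K$-Lipschitz in the first variable and $Kn$-Lipschitz in the second. Let $Z$ be the Borel set of $(s,\beta)\in\T^2$ such that $(\beta,f(s,\beta))$ is regular for $f$ and
\begin{equation*}
|f(s,\beta)-g(s+x\beta,\beta)|\le n^{-360}.
\end{equation*}
We claim that
\begin{equation}\label{Zbound}
|Z|\le x^{-2}.
\end{equation}
The map $(u,\beta)\mapsto(u-x\beta,\beta)$ preserves measure. So it is enough to prove this bound for each of the sets $Z_u=\{\beta:(u-x\beta,\beta)\in Z\}$.

Put $\rho_j=\frac12(n/|x|)^j$ for $0\le j\le4$, and note that $\rho_j\ge n^{-360}$. Let $j\le3$, and let $A'$ be an arc of length $\rho_j/|x|$ containing a point $\beta_0\in Z_u$. Put $E_0=f(u-x\beta_0,\beta_0)$. For $\beta\in Z_u\cap A'$ and $s=u-x\beta$,
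\begin{align*}
|f(s,\beta_0)-E_0|&\le|f(s,\beta_0)-f(s,\beta)|+|f(s,\beta)-g(u,\beta)|\\
&\quad+|g(u,\beta)-g(u,\beta_0)|+|g(u,\beta_0)-E_0|\\
&\le2K\rho_{j+1}+2n^{-360}\le4K\rho_{j+1}.
\end{align*}
Choose a maximal $\rho_{j+1}$-separated family among these points $s$. The open arcs of length $\rho_{j+1}$ centered at its members are disjoint, and $|f(\cdot,\beta_0)-E_0|\le5K\rho_{j+1}$ on them. By \eqref{Regular} for $(\beta_0,E_0)$, the family has at most $5Kn^3$ members. The map $\beta\mapsto u-x\beta$ dilates $A'$ by the factor $|x|$ onto an arc of length at most $1/2$. Hence $Z_u\cap A'$ is covered by at most $10Kn^3$ arcs of length $\rho_{j+1}/|x|$.

Start with $2|x|$ arcs of length $\rho_0/|x|$ covering $\T$, and apply this four times. As $|x|\ge n^9$, we get
\begin{equation*}
|Z_u|\le\big(10Kn^4/|x|\big)^4\le x^{-2}
\end{equation*}
for large $n$. This proves \eqref{Zbound}.

For fixed $\beta$, the map $s\mapsto f(s,\beta)$ increases measure by a factor at most $K$. For each $x$ there are at most $Cn^4$ choices of $f$, $I$ and $g$. The pairs $(\beta,E)$ not yet accounted for thus have measure at most
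$Cn^4\sum_{|x|\ge n^9}x^{-2}\le Cn^{-5}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{Loc}}
\begin{proof}
Let $M$ be large, and put $n_0=M^{2d+2}$ and $n_{i+1}=n_i^{10}$.

\emph{Step 1: choice of parameters.} At scale $n$, divide $\T$ into $n^{400}$ closed arcs of equal length, called cells. Fix $(y,\alpha)$. As a function of $s$, each eigenvalue of $H_{\Lambda_n}$ or $H_{\Lambda_{n^{10}}}$ maps each cell onto a closed interval. Let $\mathcal C_n$ be the closed set of $(y,\alpha,E)$ such that $E$ is within $n^{-500}$ of an endpoint of one of these intervals. For fixed $(y,\alpha)$, such $E$ have measure at most $Cn^{-90}$.

Let $\mathcal G$ be the set of $(y,\alpha,E)\in Y\times\mathcal A_M\times J$ such that
\begin{itemize}
\item $\alpha$ satisfies \eqref{DC} with $n=n_0$, and $L(\alpha,E)\ge\gamma$;
\item $(\alpha,E)\notin\mathcal B_{n_i}$ and $(y,\alpha,E)\notin\mathcal C_{n_i}\cup\mathcal D_{n_i}$ for all $i\ge0$.
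\end{itemize}
The cube $\mathcal A_M$ has side comparable to $1/M$. The frequencies violating \eqref{DC} have measure at most $Cn_0^{-1/2}=CM^{-d-1}=o(|\mathcal A_M|)$. By Lemma \ref{Double}, $\mathcal D_{n_i}$ occupies a proportion $O(n_i^{-2}+Mn_i^{-5})$ of $Y\times\mathcal A_M\times J$. Together with Lemmas \ref{Green} and \ref{Initial}(2), this shows that the proportion occupied by $\mathcal G$ tends to $1$ as $M\to\infty$.

\emph{Step 2: construction of an eigenfunction.} Fix $(y,\alpha,E)\in\mathcal G$ and write $H(s)=H_{V,\alpha,(s,y)}$. We construct points $s_i$ and unit vectors $\psi_i$ supported in $\Lambda_{n_i}$ such that
\begin{equation}\label{Induct}
\|(H(s_i)-E)\psi_i\|\le n_i^{-500},\qquad|s_{i+1}-s_i|\le n_i^{-400}.
\end{equation}
Lemma \ref{Initial}(1) provides $s_0$ and $\psi_0$.

Suppose $s_i$ and $\psi_i$ have been found. Both $H_{\Lambda_{n_i}}(s_i)$ and $H_{\Lambda_{n_{i+1}}}(s_i)$ have an eigenvalue within $n_i^{-500}$ of $E$. Take a cell of scale $n_i$ containing $s_i$. Since $(y,\alpha,E)\notin\mathcal C_{n_i}$, the range of each of these two eigenvalues on that cell contains $E$. So the cell contains points $s_i'$ and $s_{i+1}$ with
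\begin{equation*}
E\in\sigma(H_{\Lambda_{n_i}}(s_i')),\qquad E\in\sigma(H_{\Lambda_{n_{i+1}}}(s_{i+1})).
\end{equation*}
Let $\psi_{i+1}$ be a real normalized eigenvector of the second matrix for the eigenvalue $E$, extended by zero.

Let $0\le j\le i$, $n_j^9\le|x|\le n_j^{90}$ and $I\subset x+\Lambda_{n_j}$. Since $(y,\alpha,E)\notin\mathcal D_{n_j}$, the spectrum of $H_I(s_j')$ is at distance more than $n_j^{-360}$ from $E$. Also $|s_{i+1}-s_j'|\le3n_j^{-400}$. Hence
\begin{equation}\label{Nonres}
\|G_I\|\le2n_j^{360}\quad\text{at }s=s_{i+1}.
\end{equation}

Now let $n_0^9\le|x|\le n_{i+1}$. As $n_j^{90}=n_{j+1}^9$, there is $j\le i$ with $n_j^9\le|x|\le n_j^{90}$. Apply \eqref{Poisson} on $I=(x+\Lambda_{n_j})\cap\Lambda_{n_{i+1}}$. An endpoint of $I$ other than $x\pm n_j$ is an endpoint of $\Lambda_{n_{i+1}}$, and contributes nothing. By \eqref{Nonres} and Lemma \ref{Green},
\begin{equation*}
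|\psi_{i+1}(x)|\le2e^{-c_0n_j}\max_\pm|\psi_{i+1}(x\pm(n_j+1))|.
\end{equation*}
It follows that $e^{c_0|x|/2}|\psi_{i+1}(x)|$ cannot attain its maximum at such an $x$. The maximum is thus attained in $|x|<n_0^9$, and
\begin{equation}\label{Decay}
|\psi_{i+1}(x)|\le e^{c_0(n_0^9-|x|)/2}\quad\text{for all }x\in\Z.
\end{equation}
In particular $|\psi_{i+1}(\pm n_{i+1})|\le e^{-c_0n_{i+1}/4}$. This gives the first bound in \eqref{Induct} for $i+1$ and completes the induction.

The points $s_i$ converge to some $s$. By \eqref{Decay}, a subsequence of the $\psi_i$ converges in $\ell^2(\Z)$ to a real unit vector $\psi$ obeying the same bound. By \eqref{Induct}, $H(s)\psi=E\psi$.

\emph{Step 3: almost every phase.} By Fubini's theorem, for a positive measure set of $\alpha\in\mathcal A_M$ the section $\mathcal G_\alpha\subset Y\times J$ has positive measure. Fix such an $\alpha$. It is Diophantine, and (i) follows from Step 2.

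Let $\mathcal K$ be the set of $(\theta,E,\psi)$ such that $E\in J$, $L(\alpha,E)\ge\gamma$, $\psi$ is a real unit vector obeying the bound in \eqref{Decay}, and $H_{V,\alpha,\theta}\psi=E\psi$. This is a compact subset of $\T^d\times J\times\ell^2(\Z)$. Cover it by finitely many compact pieces, on each of which any two vectors satisfy $\langle\psi,\psi'\rangle\ge1/2$. The identity
\begin{equation*}
(E-E')\langle\psi,\psi'\rangle=\langle(H_{V,\alpha,\theta}-H_{V,\alpha,\theta'})\psi,\psi'\rangle
\end{equation*}
shows that $|E-E'|\le2K|\theta-\theta'|$ on each piece.

For a positive measure set of $y$, the energies occurring in $\mathcal K$ with $\theta\in\T\times\{y\}$ have positive measure. They form finitely many Lipschitz images of the corresponding sets of $s$, so the latter cannot all be null. Hence the projection of $\mathcal K$ to $\T^d$ has positive measure. By ergodicity, its translates by multiples of $\alpha$ cover almost every phase. Translating the phase by $\alpha$ only shifts the eigenfunctions, so (ii) holds.

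Since $\mathcal A_M$ shrinks to $\alpha_0$ as $M\to\infty$, the theorem follows.
\end{proof}

\appendix
\section{Proofs of Lemmas \ref{Weyl}, \ref{Thin} and \ref{Green}}

\noindent{\bf Proof of Lemma \ref{Weyl}}
\begin{proof}
Cut $[1,Mq]$ into blocks of length $mq$ and one shorter block. Each cut is a rank two perturbation, so the eigenvalue count changes by $O(M/m+mq)$. On the block beginning after the site $jmq$, the potential differs from that of $H_{V,\alpha_0,\theta+jm\xi/M}$ by a quantity that tends to zero uniformly as $M\to\infty$ with $m$ fixed. The restriction of $H_{V,\alpha_0,\theta'}$ to $m$ periods has $mqN(\theta',E)+O(1)$ eigenvalues in $(-\infty,E]$, uniformly in $\theta'$ and $E$.

As $N$ is uniformly continuous, the normalized count differs from a Riemann sum for $\Phi$ by $O(1/m)+o(1)$. Let $M\to\infty$ and then $m\to\infty$.
\end{proof}

\noindent{\bf Proof of Lemma \ref{Thin}}
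\begin{proof}
Let $E\le b$ lie in the spectrum. There is a Bloch solution $\psi$ with $|\psi|$ periodic and $\max|\psi|=1$. On a run of at least $\delta q-1$ consecutive sites the potential is at least $E+2+\delta$. At these sites,
\begin{equation*}
|\psi(x)|\le\frac2{2+\delta}\max_\pm|\psi(x\pm1)|.
\end{equation*}
Let $x_0$ and $x_0+1$ be two middle sites of the run, chosen independently of $E$. Iteration gives $|\psi(x_0)|,|\psi(x_0+1)|\le e^{-c'q}$ for large $q$, with $c'=c'(\delta)>0$.

Let $I=[x_0+1,x_0+q]$. Then $\|\psi1_I\|\ge1$ and $\|(H_I-E)\psi1_I\|\le2e^{-c'q}$. So $E$ is within $2e^{-c'q}$ of one of the $q$ eigenvalues of $H_I$. The set of such $E$ has measure at most $4qe^{-c'q}$.
\end{proof}

\noindent{\bf Proof of Lemma \ref{Green}}
\begin{proof}
Let $\Gamma\ge1$ be an upper bound for $\ln\|A_1\|$ for $E\in J$. Put $\kappa=\gamma/(4\Gamma)$ and $\ell=\lfloor n^{1/(100d)}\rfloor$. Let $\mathcal R(\alpha,E)$ be the set of $\theta$ for which one of the four matrices $H_T$, with $T$ as in \eqref{Four}, has an eigenvalue within $\ell^{-3}$ of $E$. By Fubini's theorem, $\int|\mathcal R(\alpha,E)|\,dE\le8\ell^{-2}$. So
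\begin{equation*}
\mathcal B_n=\{(\alpha,E)\in\T^d\times J:|\mathcal R(\alpha,E)|>\kappa\}
\end{equation*}
satisfies the required measure bound.

Let $(\alpha,E)$ be as in the lemma. We have $\int\ln\|A_\ell\|\ge\gamma\ell$ and $\ln\|A_\ell\|\le\Gamma\ell$. Hence $\|A_\ell\|\ge e^{\gamma\ell/2}$ on a set of measure at least $2\kappa$. Removing $\mathcal R(\alpha,E)$ leaves a set $\Theta$ with $|\Theta|\ge\kappa$. Moving a point of $\Theta$ by at most $\ell^{-5}$ moves each eigenvalue by at most $K\ell^{-5}$. On the $\ell^{-5}$-neighborhood $\Theta'$ of $\Theta$ we therefore have
\begin{equation}\label{Large}
\max_T|P_T|\ge\tfrac12e^{\gamma\ell/2}(1-K\ell^{-2})^\ell\ge e^{\gamma\ell/3}.
\end{equation}

Rescale a fixed smooth bump to obtain $\varphi\ge0$ with integral $1$ and support in $\{|\theta|<\ell^{-5}\}$. Put $\chi=1_\Theta*\varphi$. Then $0\le\chi\le1_{\Theta'}$, $\int\chi\ge\kappa$, and
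\begin{equation*}
\sum_k|k|^{d+1}|\hat\chi(k)|\le C\ell^{5(2d+1)}\le Cn^{1/4}.
\end{equation*}
Summing geometric series and using \eqref{DC}, we get for every $\theta$ and every finite interval $S\subset\Z$
\begin{equation*}
\#\{m\in S:\theta+m\alpha\in\Theta'\}\ge\sum_{m\in S}\chi(\theta+m\alpha)\ge\kappa\,\#S-Cn^{3/4}.
\end{equation*}

By symmetry we may assume $x'\ge x+n$. The interval $S=[x,x'-\ell-1]$ contains at least $\kappa n/2$ such integers $m$. Among them we can select $r\ge\kappa n/(4\ell)$ that are at least $2\ell$ apart. By \eqref{Large}, this gives $r$ disjoint, non-adjacent intervals $T_1,\dots,T_r$ strictly between $x$ and $x'$ with $|P_{T_j}|\ge e^{\gamma\ell/3}$.

Apply \eqref{Factor} to the rightmost of these intervals. Then apply it to the first factor with the next interval, and so on. We obtain
\begin{equation*}
|G_I(x,x')|\le(2n^{360})^{r+1}e^{-r\gamma\ell/3}\le e^{-r\gamma\ell/4}\le e^{-\gamma\kappa n/16}
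\end{equation*}
for large $n$. The lemma follows with $c_0=\gamma\kappa/16$.
\end{proof}

\end{document}
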